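\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,bm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\Lout}{\mathfrak{L}_{\mathrm{out}}}
\newcommand{\brho}{{\bm\rho}}
\newcommand{\bM}{\overline{\mathcal{M}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hilb}{Hilb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{corx}{Corollary}
\renewcommand{\thecorx}{\Alph{corx}}
\newtheorem{lemma}{Lemma}[section]
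\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newtheorem{example}[lemma]{Example}

\begin{document}

\title[On semiampleness of bundles of coinvariants]{On semiampleness of bundles of coinvariants\\ on moduli of curves of positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bundles of coinvariants of affine vertex operator algebras at integrable levels are globally generated on moduli of stable rational curves, but not in higher genus. We prove that in every genus they become semiample after a twist by the Hodge class, and that every twist beyond the nef threshold works. The proof realizes conformal blocks as functions on spaces of Schottky representations, and uses a new semiampleness criterion in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}

A large supply of morphisms from $\bM_{0,n}$ comes from representation theory. Modules $W^1,\dots,W^n$ over a strongly rational vertex operator algebra $V$ (a VOA) define a vector bundle of coinvariants $\VV_g(V;W^\bullet)$ on $\bM_{g,n}$ \cite{tuy,dgt2}. Fakhruddin showed that for affine VOAs these bundles are globally generated when $g=0$ \cite{fakhr}. Damiolini and Gibney extended this to all VOAs of CFT-type that are strongly generated in degree 1 \cite{DG}. Further globally generated bundles, again in genus zero, were found in \cite{AL,CL}.

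The problem in positive genus is left open in \cite{DG}. There the bundles can have negative degree on curves. What is known concerns special families: holomorphic VOAs give multiples of the Hodge class $\lambda$ \cite[\S 6]{DG}, and numerical criteria for pointed VOAs are given in \cite{Luo}.

We settle the problem, up to one endpoint, for the strongly rational VOAs covered by \cite[Theorem 1]{DG}. For a vector bundle $\VV$ and $t\in\QQ$, we say that $\VV\langle t\lambda\rangle$ is \emph{nef}, or \emph{semiample}, if the class $\Oo(1)+t\lambda$ on the projective bundle of quotients $\PP(\VV)$ has this property. We work over $\CC$.

\begin{thm}\label{thm:main}
Let $V$ be a strongly rational VOA, strongly generated in degree 1. Let $\VV=\VV_g(V;W^\bullet)$ be a nonzero bundle of coinvariants on $\bM_{g,n}$ defined by simple $V$-modules, with $g\ge1$. There is a real number $t_0$ such that $\VV\langle t\lambda\rangle$ is not nef for $t<t_0$, and is semiample for every rational $t>t_0$.
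\end{thm}

In particular, Theorem \ref{thm:main} applies to the Verlinde bundles of every simple Lie algebra, at every positive integer level and for all weights. The twist cannot be omitted, and semiampleness cannot be improved to global generation, however large $t$ is (\S\ref{sec:ex}). For first Chern classes the threshold is explicit: by Corollary \ref{cor:div}, the divisor $c_1(\VV)+s\lambda$ is semiample as soon as it is positive on a family of elliptic tails. So conformal block divisors define morphisms from $\overline{M}_{g,n}$ in every genus. Corollary \ref{cor:fib} identifies the curves in $\PP(\VV)$ that are contracted.

That some twist is nef is elementary (Lemma \ref{lem:nef}). The content of Theorem \ref{thm:main} is the existence of sections, which in characteristic zero is a separate matter. Keel showed that the nef and big class $\psi$ on $\overline{M}_{g,1}$ is not semiample for $g\geq 3$ \cite{Keel}, and Choi found large faces of the nef cone whose general element is not semiample \cite{Choi}. Their obstruction lives on a thickening of the diagonal in a surface $C\times C$ on which $\lambda$ is trivial, so no twist by $\lambda$ removes it.

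We next describe the method. Let $L$ be a line bundle on a complex space $N$. A \emph{unitary realization} of $L$ is a nowhere vanishing holomorphic map $\Phi\colon L^{-1}\to\Hh$ to a flat unitary bundle of Hilbert spaces, possibly of infinite rank. Locally, $\Phi$ is a holomorphic map to a projective Hilbert space. Two points of an analytic subset $B\subset N$ lie on the same \emph{leaf} in $B$ if they are joined by a path in $B$ along which this map is locally constant. On each leaf, $L$ is a flat line bundle.

\begin{thm}\label{thm:crit}
Let $\tau\colon X\to A$ be a morphism of projective varieties, $H$ an ample line bundle on $A$, and $L$ a line bundle on $X$ with $L-\tau^*H$ nef. Suppose that each fiber $B$ of $\tau$ has an analytic neighborhood on which $L$ has a unitary realization such that
\begin{enumerate}
\item every leaf in $B$ is Zariski closed, and
\item on every leaf in $B$, the flat line bundle $L$ has finite monodromy.
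\end{enumerate}
Then $L$ is semiample.
\end{thm}

We apply Theorem \ref{thm:crit} to the map from $\PP(\VV)$ to the Satake compactification. Near a fiber, the fundamental groups of the curves map compatibly to a free group $F$. A conformal block for the group $G$ determines an entire function on $\Hom(F,G)$. For $K\subset G$ maximal compact, Haar measure on $\Hom(F,K)$ is invariant under $\Aut(F)$, and this gives a unitary realization. To verify (1) and (2), we use Hodge theory to control how nodes and marked points can move along a leaf. We then use that $\Aut(F)$ preserves both an inner product and a lattice in the coordinate ring of $\Hom(F,G)$.

Several ideas come from earlier work. Twisting correlation functions by Schottky representations, and differentiating in the twists, is due to Bernard \cite{Bernard}. For theta functions on unitary Schottky space see Tyurin \cite{Tyurin}, and for the Schottky map near the trivial bundle see Florentino \cite{Flor}. Conditions (1) and (2) are analogues of the integrability and torsion combinatorial monodromy conditions of Bakker, Filipazzi, Mauri and Tsimerman for Hodge bundles \cite{BFMT} (see also \cite{HLS}). Theorem \ref{thm:crit} involves no variation of Hodge structure. Its proof follows Keel's strategy of extending sections from smaller subschemes \cite{Keel}, thickened as in \cite{Birkar}.

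Background is given in \S\ref{sec:back}, and the unitary realization is constructed in \S\ref{sec:flat}. Its leaves are studied in \S\ref{sec:prep}. Theorem \ref{thm:crit} is proved in \S\ref{sec:crit}, which can be read on its own, and Theorem \ref{thm:main} in \S\ref{sec:proof}. We close with corollaries, examples and questions.

\section{Background}\label{sec:back}

\subsection{Coinvariants}\label{sec:coinv}
Let $\g$ be a simple Lie algebra with normalized invariant form $(\,,\,)$, let $G$ be its simply connected group, and let $K\subset G$ be maximal compact. Fix $\ell\in\ZZ_{>0}$. The simple $L_\ell(\g)$-modules $W^i$ are the integrable highest weight modules of level $\ell$. Write $W=\bigotimes W^i$, and let $W_0=\bigotimes W^i_0$ be its part of degree zero.

Let $\pi\colon\mathcal C\to S$ be a family of stable curves with marked points $P=P_1+\dots+P_n$. Locally on $S$, we add auxiliary points carrying the vacuum module, to get a divisor $D\supset P$ that meets every component of every fiber. Choose coordinates $z_i$ along $D$, and set
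\[
\LL=\bigoplus_i\g\otimes\Oo_S(\!(z_i)\!),\qquad \LL_+=\bigoplus_i\g\otimes\Oo_S[\![z_i]\!],\qquad \Lout=\g\otimes\pi_*\Oo(*D)\subset\LL .
\]
Then $\LL$ acts projectively on $W\otimes\Oo_S$, with cocycle $\ell\sum_i\Res(df,f')$, and
\[
\VV=(W\otimes\Oo_S)/\Lout(W\otimes\Oo_S).
\]
This is a vector bundle, and it is independent of the auxiliary points by propagation of vacua \cite{tuy}. As in \cite{fakhr,DG}, coordinate changes act on $W$ fixing $W_0$, and $\VV$ descends to $\bM_{g,n}$. Elements of $\VV^\vee$ are \emph{conformal blocks}.

A VOA as in Theorem \ref{thm:main} is a tensor product of algebras $L_{\ell_j}(\g_j)$ \cite{DM}. The construction above applies to $\bigoplus\g_j$, and gives the tensor product of the bundles of the factors. This agrees with the bundle of \cite{dgt2}: it surjects onto it, and the surjection is an isomorphism at smooth curves \cite[\S 9.3]{bzf}.

\subsection{Semiample bundles}

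\begin{lemma}\label{lem:basic}
On normal projective varieties the following hold.
\begin{enumerate}
\item A line bundle is semiample if its pullback by a surjective morphism is.
\item If $E$ and $E'$ are semiample vector bundles, so are $E\otimes E'$ and $\det E$.
\item If $\lambda$ and $L+t_1\lambda$ are semiample and $L+t_0\lambda$ is nef, then $L+t\lambda$ is semiample for all rational $t>t_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is standard \cite{Fujita}. For (2), $E$ is semiample if and only if $\Sym E$ is finite over $\Oo\otimes R$ for some finitely generated graded algebra $R$ of global sections. So $\Sym(E\otimes\CC^r)\otimes\Sym(E'\otimes(\CC^r)^\vee)$ has this property, with an $R$ that we may take bigraded and $\mathrm{GL}_r$-stable. By Hilbert's theorem the property passes to the $\mathrm{GL}_r$-invariants, which form $\Sym(E\otimes E')$ for large $r$. For $\det E$, use the $\mathrm{SL}_r$-invariants of $\Sym(E\otimes\CC^r)$, with $r$ the rank of $E$.

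For (3), consider the contraction defined by $L+(t_1+1)\lambda$. Both $L$ and $\lambda$ descend to its image as $\QQ$-line bundles. There $L+t\lambda$ is the sum of an ample class and a nef class.
\end{proof}

\subsection{The Hodge class}\label{sec:hodge}
Sending a stable curve to the Jacobian of its normalization defines a morphism $\tau$ to the Satake compactification of $\mathcal A_g$ \cite{Nam}. A multiple of $\lambda$ is the pullback of an ample class under $\tau$.

By Lemma \ref{lem:basic}(1), applied on coarse spaces, we may add a point carrying the vacuum module and assume $n\ge1$. We may also pull back to a smooth projective variety $M$ with a surjective, generically finite map to $\bM_{g,n}$. We do so, and put $X=\PP(\VV)$ over $M$. A point of $X$ is a point of $M$ together with a nonzero conformal block up to scale. Until the end of \S\ref{sec:prep}, we take $V=L_\ell(\g)$.

The next lemma uses a filtration in the spirit of \cite{tuy}.

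\begin{lemma}\label{lem:nef}
The bundle $\VV\otimes\lambda^t$ is nef for $t\gg0$.
\end{lemma}

\begin{proof}
Let $W^{(k)}\subset W\otimes\Oo$ be spanned by products of at most $k$ elements of $\LL$ applied to $W_0$, and let $\VV_k$ be its image in $\VV$. The surjection $\LL^{\otimes k}\otimes W_0\to\VV_k/\VV_{k-1}$ is symmetric. It vanishes if a factor lies in $\Lout$ (move it to the left) or in $\LL_+$ (move it to the right). We have $\LL/(\Lout+\LL_+)=\g\otimes\mathbb E^\vee$, where $\mathbb E$ is the Hodge bundle. So there are surjections
\[
(\g\otimes\mathbb E^\vee)^{\otimes k}\otimes W_0\longrightarrow\VV_k/\VV_{k-1}.
\]
They are compatible with adding auxiliary points. By induction, $\VV_k$ does not depend on those points, so it is defined on all of $M$. For some $k_0$ we have $\VV_{k_0}=\VV$. As $\mathbb E$ is nef, so is $\mathbb E^\vee\otimes\lambda=\bigwedge^{g-1}\mathbb E$. Thus for $t\ge k_0$, the graded pieces of $\VV\otimes\lambda^t$ are quotients of nef bundles. On a smooth curve mapping to $M$, every quotient line bundle of $\VV\otimes\lambda^t$ receives a nonzero map from one of these bundles, and so has nonnegative degree.
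\end{proof}

\section{Flat Hilbert bundles associated to coinvariants}\label{sec:flat}

Fix a fiber $M_a\subset M$ of $\tau$, and let $B\subset X$ be its preimage.

\subsection{A local system of free groups}\label{sec:free}
By Torelli's theorem, the normalizations of all curves in $M_a$ have the same components $C_1,\dots,C_k$ of positive genus. We allow $k=0$. For each $i$, fix a surjection $\pi_1(C_i)\to F_i$ onto a free group of rank $g_i=g(C_i)$.

Let $b'\in M_a$ be close to $b\in M_a$. The two curves have the same geometric genus and the same $k$. So each normalized component of positive genus at $b'$ specializes to a single $C_i$ with rational trees attached. Since the mapping class group acts properly discontinuously on Teichm\"uller space, this specialization is homotopic to an isomorphism with $C_i$, unique up to translation when $g_i=1$. It follows that the identifications of these components with $C_1,\dots,C_k$, taken up to translations, form a finite covering space $M_a^\sharp\to M_a$. Let $B^\sharp\to B$ be its pullback.

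At a point of $M^\sharp_a$ with curve $(C,P)$, let $C/P$ be the space obtained by identifying the marked points. Let $F$ be the quotient of $\pi_1(C/P)$ by the normal subgroup generated by the kernels of the maps $\pi_1(C_i)\to F_i$. Then
\[
F\cong F_1*\dots*F_k*F'
\]
is free of rank $g+n-1$, where $F'$ is the fundamental group of the dual graph with the ends of its legs identified. A point of $\Hom(F,G)\cong G^{g+n-1}$ is a $G$-local system on $C$, framed at $P$, whose monodromy on each $C_i$ factors through $F_i$.

Over a small contractible neighborhood $S\subset M$ of our point, the family retracts onto $C$. This gives a homomorphism $\pi_1(\mathcal C/P)\to F$. At nearby points of $M_a^\sharp$ it induces a surjection between free groups of the same rank, hence an isomorphism. So the groups $F$ form a local system on $M^\sharp_a$. By construction,
\begin{equation}\label{eq:conj}
\text{each monodromy automorphism of $F$ restricts on each $F_i$ to conjugation by an element of $F$.}
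\end{equation}
We also note that
\begin{equation}\label{eq:onto}
H^1(F_i,\CC)\to H^1(C_i,\Oo)\ \text{ is bijective, and }\ H^1(F,\CC)\to H^1(C,\Oo)\ \text{ is surjective.}
\end{equation}
Indeed, $H^1(F_i,\CC)$ is stable under conjugation, and it is isotropic because $H^2(F_i,\CC)=0$. So it contains no nonzero holomorphic form. The kernel of $H^1(C,\Oo)\to\bigoplus H^1(C_i,\Oo)$ is the first cohomology of the dual graph, which comes from $H^1(F',\CC)$.

\subsection{Conformal blocks as functions}
Let $\mathscr F$ be the space of holomorphic maps $\Hom(F,G)\to W_0^\vee$.

\begin{proposition}\label{prop:theta}
There is a fiberwise linear holomorphic map $\Theta\colon\VV^\vee|_S\to\mathscr F$, depending only on the homomorphism $\pi_1(\mathcal C/P)\to F$, which is injective on the fiber at the center of $S$.
\end{proposition}

\begin{proof}
Put $R=\Hom(F,G)$. On $\mathcal C\times R$ there is a universal $G$-bundle $E$, flat along $\mathcal C$ and framed at $P$. Frame it at the auxiliary points by transport along paths. On a suitable cover $\{U_\alpha\}$ of $\mathcal C$, it has transition functions $g_{\alpha\beta}\colon R\to G$. Define $\LL$ and $\LL_+$ over $S\times R$ as in \S\ref{sec:coinv}, and use the flat frames along $D$ to embed $\Lout:=\pi_*\ad E(*D)$ in $\LL$. The cocycle vanishes on $\Lout$ by the residue theorem. Set
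\[
\mathcal V=(W\otimes\Oo_{S\times R})/\Lout(W\otimes\Oo_{S\times R}).
\]
Its restriction to $S\times\{1\}$ is $\VV$.

\emph{Coherence.} Locally, $R^1\pi_*\ad E((N-1)D)=0$ for some $N\geq1$. So for $x\in\g$ and $m\ge N$, there is an element of $\Lout$ equal to $xz_i^{-m}$ up to poles of order less than $N$. By induction on the degree, $\mathcal V$ is generated by homogeneous lifts of a basis of $\bigotimes_iW^i/(z^{-N}\g[z^{-1}])W^i$. Each factor is a cyclic module over the finite dimensional Lie algebra $\g[z^{-1}]/z^{-N}\g[z^{-1}]$, which is spanned by elements acting locally nilpotently. So each factor is finite dimensional, and $\mathcal V$ is of finite type. The relations form an increasing union of coherent sheaves, which is locally stationary. Thus $\mathcal V$ is coherent.

\emph{A connection along $R$.} Let $v$ be a local vector field on $R$. Since $R^1\pi_*\ad E(*D)=0$, there are $\g$-valued functions $\xi_\alpha$, with poles only along $D$, such that
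\[
\xi_\alpha=\Ad(g_{\alpha\beta})\,\xi_\beta-v(g_{\alpha\beta})\,g_{\alpha\beta}^{-1}.
\]
Their expansions along $D$ give an element $\xi_v\in\LL$, well defined modulo $\Lout$. Put $\nabla_v=v+\xi_v$. For $f\in\Lout$,
\[
[\nabla_v,f]=\big(v(f)+[\xi_v,f]\big)+\ell\sum\Res(d\xi_v,f).
\]
The first term lies in $\Lout$. The second vanishes, because the relative differentials $d\xi_\alpha$ glue to a global $\ad E$-valued form. So $\nabla$ is an $\Oo_S$-linear connection on $\mathcal V$ along $R$.

Modulo $\Lout$, its curvature on $v,v'$ is the function $\ell\sum\Res(d\xi_v,\xi_{v'})$. At a smooth curve and a point $\rho\in R$, Riemann's bilinear relation identifies this with a multiple of the cup product of the period classes of $d\xi_v$ and $d\xi_{v'}$. These classes come from $H^1(F,\g_\rho)$, and $H^2(F,\CC)=0$. Smooth curves are dense in $S$, so $\nabla$ is flat.

A coherent sheaf with a connection is locally free, so the fiber dimension of $\mathcal V$ is constant on each $\{s\}\times R$. It is also constant on $S\times\{1\}$. Hence $\mathcal V$ is a vector bundle. As $R$ is simply connected, each $\varphi\in\VV_s^\vee$ extends uniquely to a horizontal section $\rho\mapsto\varphi_\rho$ of $\mathcal V^\vee$, holomorphically in $(s,\varphi)$. Define
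\[
\Theta_\varphi(\rho)=\varphi_\rho|_{W_0}.
\]
A change of coordinates, or of frames at the auxiliary points, acts on $W$ fixing $W_0$ and intertwines the connections. Adding an auxiliary point gives a horizontal map, which is an isomorphism at $\rho=1$. So $\Theta$ is independent of these choices.

\emph{Injectivity.} Restrict to the central curve and to the germ of $R$ at $1$. By \eqref{eq:onto} and Nakayama's lemma, the $\xi_v$ generate $\LL/(\Lout+\LL_+)=R^1\pi_*\ad E$. Define $W^{(k)}$ as in Lemma \ref{lem:nef}, and suppose that the horizontal section $\varphi$ kills $W^{(k)}$. It then kills $\Lout W^{(k)}$ and $\LL_+W^{(k)}\subset W^{(k)}$. For $u\in W^{(k)}$ we also have $\varphi(\xi_vu)=v(\varphi(u))-\varphi(v(u))=0$. So $\varphi$ kills $W^{(k+1)}$. By induction, $\Theta_\varphi=0$ implies $\varphi=0$.
\end{proof}

Haar measure on $\Hom(F,K)\cong K^{g+n-1}$ is invariant under Nielsen transformations, hence under $\Aut(F)$. Restriction embeds $\mathscr F$ in $L^2(\Hom(F,K))\otimes W_0^\vee$. After fixing an inner product on $W_0$, the inclusion $\Oo(-1)\subset\VV^\vee$ makes $\Theta$ a unitary realization of $\Oo(1)$ on $B^\sharp$.

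\subsection{Gluing parameters}\label{sec:glue}
Let $\Gamma$ be the dual graph of a curve in $M_a^\sharp$, with $e$ edges. Gluing along $\Gamma$ defines a morphism
\[
\prod_iC_i[m_i]\times\prod_v\bM_{0,m_v}\longrightarrow\bM_{g,n}.
\]
Here $C_i[m_i]$ is the Fulton--MacPherson space, which parametrizes $m_i$ points on $C_i$ with rational trees attached. Let $Q_\Gamma$ be the reduced fiber product of this morphism with $X$. It is projective and maps to $B^\sharp$. We call the half-edges and legs at the vertices of positive genus \emph{slots}. A slot $j$ on $C_i$ has a position $p_j\colon Q_\Gamma\to C_i$.

A point of $B^\sharp$ with dual graph $\Gamma$ lifts to a point of $Q_\Gamma$ at which the positions are distinct. By properness, a germ of a holomorphic disc in $B^\sharp$ whose general point has dual graph $\Gamma$ lifts to $Q_\Gamma$ after a ramified base change.

Let $\brho=(\rho_i)\in\prod_i\Hom(F_i,G)$, and let $E_{\rho_i}$ be the corresponding flat bundle on $C_i$. For $w\in Q_\Gamma$, pull back $E_{\rho_i}$ to the piece of the curve at the vertex $i$, and take the trivial flat bundle on the other pieces. Let $R_\brho(w)\cong G^{e+n}$ be the variety of choices of a gluing isomorphism at each edge and a frame at each marked point. The group of automorphisms of the fiber of $E_{\rho_i}$ at $p_j(w)$ acts on $R_\brho(w)$, and we say that it acts \emph{in the slot $j$}. As $w$ varies, the $R_\brho(w)$ form the flat bundle associated to $\prod_jp_j^*E_{\rho_i}$.

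The natural maps $R_\brho(w)\to\Hom(F,G)$ are horizontal in $w$, and as $\brho$ varies their images cover $\Hom(F,G)$. Write $\Theta_\brho$ for the pullback of $\Theta$ to $R_\brho(w)$.

\begin{lemma}\label{lem:poly}
The functions $\Theta_\brho$ lie in a finite dimensional subspace of $\CC[G^{e+n}]\otimes W_0^\vee$, stable under the action in each slot, and independent of $w$ and $\brho$.
\end{lemma}

\begin{proof}
Fix $w$ and $\brho$. Let $\LL'$ be the Lie algebra of sections of $\ad E(*D)$ on the disjoint union of the pieces, and let $\LL''$ be the ideal of those vanishing at the $2e$ gluing points. As in the proof of coherence above, $W/\LL''W$ is finite dimensional. It is a representation of $\LL'/\LL''\cong\g^{2e}$, hence of $G^{2e}$.

Every fiber of $\mathcal V$ over $R_\brho(w)$ is a quotient of $W/\LL''W$. If $v$ is the change of gluing given by $x\in\g^{2e}$, we may take for $\xi_v$ an element of $\LL'$ with values $-x$ at the gluing points. So a horizontal section of $\mathcal V^\vee$ is a $G^{2e}$-equivariant function of the gluing isomorphisms, with values in $(W/\LL''W)^\vee$. A change of frame at $P_i$ acts through the representation $W^i_0$. Thus $\Theta_\brho$ is a regular function.

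Membership of $\Theta_\brho$ in a given stable finite dimensional subspace is a closed analytic condition on $(w,\brho)$. An increasing sequence of such subspaces exhausts all regular functions, so Baire's theorem gives one that works everywhere.
\end{proof}

Hence $\Theta_\brho$ is a holomorphic section of $\Ee_\brho\otimes\Oo(1)$, where $\Ee_\brho$ is a flat bundle of finite rank on $Q_\Gamma$. It is unitary if all $\rho_i$ take values in $K$.

\section{Preparations for the proof of Theorem \ref{thm:main}}\label{sec:prep}

In this section we prove the following.

\begin{proposition}\label{prop:leaves}
Every leaf of $\Theta$ in $B^\sharp$ is a closed analytic subset, on which $\Oo(1)$ has finite monodromy.
\end{proposition}

\subsection{Motion of the slots along a leaf}
Suppose that all $\rho_i$ take values in $K$. A class in $H^1(F_i,\g_{\rho_i})$ has a harmonic representative on $C_i$, whose $(1,0)$-part lies in $H^0(C_i,\ad E_{\rho_i}\otimes\omega_{C_i})$.

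\begin{lemma}\label{lem:hodge}
Let $\eta$ be such a $(1,0)$-part, and let $\Delta\to Q_\Gamma$ be a holomorphic disc along which $\Theta$ is constant up to scale. Then on $\Delta$,
\[
\sum_j(p_j^*\eta)\cdot\Theta_\brho=0,
\]
where $j$ runs over the slots on $C_i$, and $p_j^*\eta$ acts in the slot $j$.
\end{lemma}

\begin{proof}
We may assume that the disc is not constant. Let $Y$ be a resolution of its Zariski closure, with K\"ahler form $\omega$. Give $\Oo(1)$ the metric induced by $\Theta$. Its curvature form $\alpha$ is semipositive, and $\ker\alpha$ consists of the tangent vectors along which the covariant derivative of $\Theta$ vanishes. Let $d$ be the maximal rank of $\alpha$. The rank drops on a proper closed analytic, hence algebraic, subset of $Y$. So a general point of $\Delta$ lifts to a point of rank $d$, where $\Delta$ is tangent to $\ker\alpha$. In particular $d<\dim Y$. Put
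\[
\Omega=\alpha^d\wedge\omega^{\dim Y-d-1}.
\]
This form is closed, and its product with any $1$-form vanishing on $\ker\alpha$ is zero.

Let $\zeta$ be the harmonic form with $\zeta^{1,0}=\eta$, and deform $\rho_i$ to first order in the corresponding direction. Up to a smooth gauge transformation, this replaces the connection $\nabla$ on $\Ee_\brho$ by $\nabla+\epsilon\beta$, with $\beta=\sum_jp_j^*\zeta$. It replaces $\sigma=\Theta_\brho$ by $\sigma+\epsilon\sigma'$, for a smooth section $\sigma'$ of $\Ee_\brho\otimes\Oo(1)$ on $Y$. The section $\sigma+\epsilon\sigma'$ is the image of $\Theta$ under a horizontal linear map. Therefore $\nabla\sigma$ and $\nabla\sigma'+\beta\sigma$ vanish on $\ker\alpha$.

Let $u=\beta^{1,0}\sigma$. As $\eta$ is closed, $\nabla u\wedge\Omega=-\beta^{1,0}\wedge\nabla\sigma\wedge\Omega=0$. Stokes' theorem and a comparison of types give
\[
0=\int_Y\langle\nabla\sigma',u\rangle\wedge\Omega=-\int_Y\langle\beta\sigma,u\rangle\wedge\Omega=-\int_Y\langle u,u\rangle\wedge\Omega .
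\]
The form $\sqrt{-1}\,\langle u,u\rangle\wedge\Omega$ is nonnegative, so it is zero. Hence $u$ vanishes on $\ker\alpha$ wherever $\alpha$ has rank $d$, and in particular on $\Delta$.
\end{proof}

\subsection{Invariants of a leaf}
We choose a set $\mathfrak S_i\subset\Hom(F_i,K)$ for each $i$. If $g_i=1$, it is the set of representations into a fixed maximal torus $\mathsf T\subset K$. We write $\Lambda$ for the weight lattice.

If $g_i\ge2$, consider the following conditions on $\rho\in\Hom(F_i,K)$:
\begin{enumerate}
\item[(a)] $\Ad\rho$ is irreducible on $\g$;
\item[(b)] $H^1(F_i,\g_\rho)$ surjects onto the coherent cohomology $H^1(C_i,\ad E_\rho)$;
\item[(c)] every quadratic differential on $C_i$ is of the form $(\eta,\eta)$, with $\eta\in H^0(\ad E_\rho\otimes\omega_{C_i})$.
\end{enumerate}
Each holds outside a proper analytic subset of $\Hom(F_i,G)$, and so for almost every unitary $\rho$. This is clear for (a), and for (b) it follows from \eqref{eq:onto}. For (c), recall that the global nilpotent cone has the same dimension as the stack of $G$-bundles \cite{Ginzburg}. So a general $G$-bundle has no nonzero nilpotent Higgs field. Its Hitchin map is then a finite map between affine spaces of the same dimension, hence onto. By \eqref{eq:onto}, the map $\rho\mapsto E_\rho$ is a submersion at the trivial representation, so it meets this general locus.

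By (b) and complex conjugation, Lemma \ref{lem:hodge} applies to \emph{every} $\eta\in H^0(\ad E_\rho\otimes\omega_{C_i})$.

Call such a $\rho$ \emph{symmetric} if $g_i=2$ and there is a flat isomorphism of Lie algebra bundles $\theta\colon\ad E_\rho\to\iota^*\ad E_\rho$, where $\iota$ is the hyperelliptic involution. By (a), $\theta$ is unique. Choose a set $\mathfrak S_i$ of positive measure, satisfying (a)--(c), whose elements are either all symmetric or all not symmetric. In the first case let $\varpi\colon C_i\to C_i/\iota$ be the quotient map. In the second let $\varpi$ be the identity of $C_i$.

Put $\mathfrak S=\prod\mathfrak S_i$. Every element of $K$ is conjugate into $\mathsf T$, and a holomorphic function on $G^{g_i}$ that vanishes on a subset of $K^{g_i}$ of positive measure is zero. Therefore
\begin{equation}\label{eq:unique}
\text{an element of $\mathscr F$ is determined by its pullbacks to $R_\brho(w)$ for $\brho\in\mathfrak S$.}
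\end{equation}

We now attach to $w\in Q_\Gamma$ a finite set $\Sigma_i(w)$ for each $i$.

Suppose $g_i\ge2$. For $q\in\varpi(C_i)$ not a branch point, let $\mathfrak a_q\subset\bigoplus_{p\in\varpi^{-1}(q)}(\ad E_{\rho_i})_p$ be the graph of $\theta$ in the symmetric case, and the whole fiber otherwise. It acts simultaneously in all slots $j$ with $\varpi p_j(w)=q$. Let $\Sigma_i(w)$ consist of the branch points of $\varpi$, and of those $q$ such that $\mathfrak a_q\Theta_\brho\ne0$ for some $\brho\in\mathfrak S$.

Suppose $g_i=1$. Then $\mathsf T$ acts in each slot on $C_i$. We say that a tuple of weights $(\mu_j)$ \emph{occurs} at $w$ if the corresponding component of $\Theta_\brho$ is nonzero for some $\brho\in\mathfrak S$. The diagonal torus consists of automorphisms of $E_{\rho_i}$, so it fixes $\Theta_\brho$, and $\sum\mu_j=0$. Let $\Sigma_i(w)\subset\Lambda\otimes\mathrm{Pic}^0(C_i)$ be the set of sums $\sum_j\mu_j\otimes p_j(w)$, for the tuples that occur.

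In both cases only the simultaneous action in all slots over a given point of $C_i$ matters, and this action is the operation of regluing a local system at that point. So $\Sigma_i(w)$ depends only on the image of $w$ in $B^\sharp$.

\begin{lemma}\label{lem:sigma}
The sets $\Sigma_i$ are constant on each leaf.
\end{lemma}

\begin{proof}
Locally a leaf is a union of connected analytic sets, so any two of its points are joined by a finite chain of holomorphic discs inside it. By \S\ref{sec:glue}, it suffices to treat a disc $\Delta\to Q_\Gamma$ on which the positions are generically distinct. Trivialize each $p_j^*E_{\rho_i}$ on $\Delta$ by a flat frame. Then $\Theta_\brho$ is constant up to scale.

If $g_i=1$, the tuples that occur do not vary along $\Delta$. Lemma \ref{lem:hodge} applies to $\eta=h\,dz$, for $h$ in the Lie algebra of $\mathsf T$ and $dz$ an invariant differential. It gives $\sum_j\mu_j(h)\,p_j^*dz=0$. Thus $\sum\mu_j\otimes p_j$ is constant.

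Let $g_i\ge2$, and let $J$ be the set of slots on $C_i$ whose position is not constant. Let $\mathfrak h\subset\g^J$ be the Lie algebra generated by the values of $(p_j^*\eta)_{j\in J}$ on tangent vectors of $\Delta$, for all $\eta$. By Lemma \ref{lem:hodge}, $\mathfrak h$ kills $\Theta_\brho$. By analytic continuation, the values of a nonzero $\eta$ on an open set span a subspace of $\g$ that is invariant under monodromy. So by (a), $\mathfrak h$ surjects onto each factor. By Goursat's lemma, $J$ is partitioned into blocks, and $\mathfrak h$ is a product of copies of $\g$, one embedded in each block by automorphisms.

If $j\ne j'$ lie in one block, there is $\theta\in\Aut(\g)$ with $p_{j'}^*\eta=\theta(p_j^*\eta)$ for all $\eta$. By (c), $p_j$ and $p_{j'}$ then have the same image under the bicanonical map. Hence $g_i=2$ and $p_{j'}=\iota p_j$. The identity $\iota^*\eta=\theta\eta$ determines $\theta$ and persists under analytic continuation. So $\theta$ extends to a global flat isomorphism, and we are in the symmetric case.

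Group the slots on $C_i$ according to the function $\varpi p_j$ on $\Delta$. We have shown that if this function is not constant, then at any point of $\Delta$ where its value $q$ is not a branch point, $\mathfrak a_q$ acting in the slots of that group kills $\Theta_\brho$. So whether $q$ lies in $\Sigma_i$ is decided by the slots with $\varpi p_j$ identically equal to $q$. This does not depend on the point of $\Delta$.
\end{proof}

\begin{lemma}\label{lem:cover}
Every leaf $Z$ is contained in the union of the images of finitely many maps $Y\to B^\sharp$ from smooth connected projective varieties, such that at each point of $Y$ the values of $\Theta$ are fixed by the monodromy of $\pi_1(Y)$ on $\mathscr F$.
\end{lemma}

\begin{proof}
Lift a point of $Z$ to $w\in Q_\Gamma$, where $\Gamma$ is its dual graph. Define a subset of $Q_\Gamma$ containing $w$ by the following conditions, imposed for all $\brho\in\mathfrak S$. For a slot $j$ on $C_i$ with $g_i\geq2$:
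\begin{enumerate}
\item if $\varpi p_j(w)\in\Sigma_i$, we require $p_j=p_j(w)$;
\item otherwise, if $j$ is the only slot over $\varpi p_j(w)$, we require that $\g$ acting in the slot $j$ kill $\Theta_\brho$;
\item otherwise there is exactly one other slot $j'$ over $\varpi p_j(w)$, and we require that $p_{j'}=\iota p_j$ and that the graph of $\theta$, acting in the slots $j,j'$, kill $\Theta_\brho$.
\end{enumerate}
For $g_i=1$:
\begin{enumerate}
\item[(4)] we require that only tuples occurring at $w$ occur, and that for each tuple occurring at $w$, the sum $\sum\mu_j\otimes p_j$ keep its value at $w$.
\end{enumerate}
This subset is closed analytic, hence projective. By Lemmas \ref{lem:poly} and \ref{lem:sigma}, only finitely many such subsets arise from points of $Z$.

Let $Y$ be a resolution of an irreducible component of one of them. A loop $\gamma$ in $Y$ acts on $\Ee_\brho$ by the holonomy of $E_{\rho_i}$ along $p_j\gamma$ in each slot $j$. For slots of type (1) the holonomy is trivial. For type (2) it fixes $\Theta_\brho$, as $G$ is connected. In case (4) we have $\sum\mu_j\otimes[p_j\gamma]=0$ in $\Lambda\otimes H_1(C_i,\ZZ)$, so the slots on $C_i$ together fix $\Theta_\brho$. For a pair of type (3), flatness of $\theta$ shows that the two holonomies correspond under $\theta$ up to an element of the center of $G$. This element defines a homomorphism from $\pi_1(Y)$ to the center. There are only finitely many such homomorphisms. After replacing $Y$ by a finite \'etale cover that kills all of them, $\pi_1(Y)$ fixes $\Theta_\brho$ for every $\brho\in\mathfrak S$. We conclude by \eqref{eq:unique}.
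\end{proof}

\subsection{A finiteness lemma}

\begin{lemma}\label{lem:arith}
Let $\mathsf F=\mathsf F_0*\mathsf F_1$ be a free group of finite rank, and let $\Pi$ be the group of its automorphisms that fix $\mathsf F_0$ pointwise. Let
\[
\mathscr P=\Oo^{\mathrm{hol}}(\Hom(\mathsf F_0,G))\otimes\CC[\Hom(\mathsf F_1,G)].
\]
Then every $\Pi$-orbit in $\mathscr P$ meets every finite dimensional subspace in a finite set.
\end{lemma}

\begin{proof}
Put $A_0=\CC[\Hom(\mathsf F_0,G)]$ and $A=\CC[\Hom(\mathsf F,G)]$. The group $\Pi$ acts $A_0$-linearly on $A$, and acts on $\mathscr P=\Oo^{\mathrm{hol}}\otimes_{A_0}A$ through the second factor. The given orbit and subspace lie in $N\otimes_{A_0}A$ for a finitely generated $A_0$-submodule $N\subset\Oo^{\mathrm{hol}}$. Being torsion free, $N$ embeds in a free module of finite rank. So $N\otimes_{A_0}A$ embeds equivariantly in a finite sum of copies of $A$, and it suffices to treat the orbit of some $f\in A$.

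The Chevalley group scheme gives a $\Pi$-stable integral form $A_\ZZ\subset A$. It is a free abelian group, since it embeds in the coordinate ring of a product of big cells. Enlarge the given subspace to $U\otimes\CC$, with $U\subset A_\ZZ\otimes\QQ$ finite dimensional. Write $f=\sum c_mf_m$, with $f_m\in A_\ZZ$ and the $c_m$ linearly independent over $\QQ$. If $\gamma f\in U\otimes\CC$, then each $\gamma f_m$ lies in the lattice $U\cap A_\ZZ$. It has the same norm as $f_m$ in $L^2(\Hom(\mathsf F,K))$, and a lattice has finitely many vectors of given norm.
\end{proof}

\subsection{Proof of Proposition \ref{prop:leaves}}
Let $\widetilde B$ be the universal cover of the component of $B^\sharp$ containing the leaf $Z$, with deck group $\Pi$. Then $\Theta$ gives a $\Pi$-equivariant map $[\Theta]$ from $\widetilde B$ to the set of lines in $\mathscr F$. The preimage of $Z$ is $\Pi\widetilde Z$, where $\widetilde Z$ is a connected component of a fiber $[\Theta]^{-1}(\CC f)$. Choose a compact set $\mathcal K\subset\widetilde B$ that meets $\widetilde Z$ and whose interior surjects onto this component of $B^\sharp$.

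Let $Y$ be as in Lemma \ref{lem:cover}. On each connected component of $Y\times_{B^\sharp}\widetilde B$, the map $\Theta$ descends to an $\mathscr F$-valued section of $\Oo(1)$ on $Y$. So its values span a space of dimension at most $h^0(Y,\Oo(1))$. Only finitely many components meet the preimage of $\mathcal K$. Hence there is a finite dimensional subspace $U\subset\mathscr F$ which contains $\gamma f$ whenever $\gamma\widetilde Z$ meets $\mathcal K$.

We claim that $\Pi f\cap U$ is finite. Adjoin free generators $v_1,\dots,v_k$ to $F$, to get
\[
\mathsf F=\mathsf F_0*\mathsf F_1,\qquad \mathsf F_0=v_1^{-1}F_1v_1*\dots*v_k^{-1}F_kv_k,\qquad \mathsf F_1=F'*\langle v_1,\dots,v_k\rangle .
\]
By \eqref{eq:conj}, an element $\gamma\in\Pi$ acts on $F_i$ by $x\mapsto u_ixu_i^{-1}$ for some $u_i\in F$. Extend it to $\mathsf F$ by $v_i\mapsto u_iv_i$. The extension fixes $\mathsf F_0$ pointwise. Given a point of $\Hom(\mathsf F,G)$, let $\brho$ be its restriction to $\mathsf F_0$. Its restriction to $F$ is obtained from the $E_{\rho_i}$ by gluings and frames which are fixed words in $\mathsf F_1$. So by Lemma \ref{lem:poly}, the components of $f$ pull back to elements of $\mathscr P$. The claim now follows from Lemma \ref{lem:arith}.

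Thus, inside the interior of $\mathcal K$, the set $\Pi\widetilde Z$ is a union of connected components of finitely many fibers of $[\Theta]$. These fibers are closed analytic sets, so $Z$ is closed analytic. The stabilizer of $\widetilde Z$ multiplies $f$ by scalars, and these form the monodromy group of $\Oo(-1)$ on $Z$. Since $\CC f\subset U$, this group is finite. \qed

\section{Proof of Theorem \ref{thm:crit}}\label{sec:crit}

Call a Zariski closed subset of $X$ \emph{null} if it is connected and $L$ has degree zero on all its curves. As $L-\tau^*H$ is nef, a null set lies in a fiber of $\tau$. A unitary realization induces a metric on $L$ with semipositive curvature, whose kernel is that of the differential of the local maps to projective Hilbert space. So these maps are locally constant on every null set in their domain. By (1), the leaves are therefore exactly the maximal null sets. As $L$ is nef, a specialization of null sets is null. We may replace $L$ by a power at any time, using a tensor power of $\Phi$.

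We show that $L|_T$ is semiample for every closed subscheme $T\subset X$. By noetherian induction, we may assume that $T$ is nonempty and that this holds for all subschemes with strictly smaller support. A \emph{class} will mean a maximal null subset of $T$, that is, a connected component of the intersection of $T$ with a leaf. The classes partition $T$.

\subsection{A family of classes}
Let $k\subset\CC$ be a countable algebraically closed field over which the algebraic data are defined. A point of a $k$-variety is \emph{generic} if it lies on no proper $k$-subvariety. For each class $Z$, with its reduced structure, consider the smallest closed $k$-subvariety of $\Hilb(T)$ containing $[Z]$. Its generic points are conjugate under $\Aut(\CC/k)$, so they are all reduced classes. As these are disjoint, its dimension is at most $\dim T$. Choose such a variety $\overline Y$ of maximal dimension $d$. All members $Z_y$, for $y\in\overline Y$, are null.

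If $y$ is generic, then $Z_y$ meets no other member $Z_{y'}$. For if they meet, then $Z_{y'}\subset Z_y$, so every element of $\Aut(\CC/k)$ fixing $y'$ fixes $y$. Then $y'$ is generic too, and $y'=y$.

Next, let $T_0$ be an irreducible component of $T$ that meets $Z_y$ for generic $y$. By maximality of $d$, a generic point of $T_0$ lies on a null subset of $T_0$ of dimension at least $\dim T_0-d$. By specialization, so does every point of $T_0$. Hence $\dim(Z_y\cap T_0)\ge\dim T_0-d$ for generic $y$. These sets are disjoint, so the family covers $T_0$.

It follows that there is a dense open $Y\subset\overline Y$ such that $U=\bigcup_{y\in Y}Z_y$ is open in $T$, and the universal family $\mathcal Z$ over $Y$ maps properly and bijectively to $U$. We give $U$ the scheme structure induced from $T$, and shrink $U$ whenever we shrink $Y$. We may assume that $Y$ is smooth and affine with \'etale coordinates $y_1,\dots,y_d$, and that $\mathcal Z\to Y$ is topologically locally trivial with reduced fibers.

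\subsection{Analytic sections near a general class}\label{sec:local}
Fix a generic $y$, and use the unitary realization given near the fiber containing $Z_y$. Let $N\subset X$ be a small neighborhood that deformation retracts onto $Z_y$. For $y'$ near $y$, the map $\pi_1(Z_{y'})\to\pi_1(N)$ is an isomorphism. So the line $\Phi(Z_{y'})$ is an eigenline for $\pi_1(N)$. Eigenlines with distinct characters are orthogonal, so by continuity the character does not depend on $y'$. By (2), we may assume it is trivial.

Pairing $\Phi$ with invariant vectors gives holomorphic sections of $L$ on $N$. One of them does not vanish on $Z_y$, and together they determine $\Phi$ on each $Z_{y'}$. Their ratios, and local functions pulled back from $A$, are constant on each $Z_{y'}$. They therefore define holomorphic functions on $Y$ near $y$. The point $y$ is isolated in their common level set: otherwise $Z_y$ would lie in a larger connected subset of $T$ inside one leaf. So finitely many of these functions define a finite map near $y$. This map is an immersion at some nearby point $y_0$. Composing with a local left inverse, we obtain:
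\begin{equation}\label{eq:an}
\begin{gathered}
\text{on an analytic neighborhood of $Z_{y_0}$ in $X$, the bundle $L$ is trivial,}\\
\text{and there is a holomorphic map $p^{\mathrm{an}}$ to $Y$ sending $Z_{y'}$ to $y'$.}
\end{gathered}
\end{equation}

We record a numerical consequence. Let $T_0$ be an irreducible component of $T$ meeting $U$, of dimension $m$. Let $r=\dim\tau(T_0)$, and let $H'$ be ample on $X$. The map $\tau$ descends to $Y$, and on its fiber through $y$ the map induced by $\Phi$ is finite near $y$. So on the general fiber $T_0\cap\tau^{-1}(\tau(y))$, the semipositive curvature form of $L$ has rank $d-r$ somewhere. Since $L-\tau^*H$ is nef,
\begin{equation}\label{eq:big}
L^d\cdot H'^{\,m-d}\cdot T_0\ \ge\ (\tau^*H)^r\cdot L^{d-r}\cdot H'^{\,m-d}\cdot T_0\ >\ 0 .
\end{equation}

\subsection{Algebraization}
By \eqref{eq:an}, the finite bijection $\mathcal Z\to U_{\mathrm{red}}$ has a holomorphic inverse near $Z_{y_0}$. After shrinking $Y$ around $y_0$, it is an isomorphism, and we get a morphism $p_0\colon U_{\mathrm{red}}\to Y$. We extend $p_0$ to $U$.

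Let $\mathfrak n$ be the nilradical of $\Oo_U$, with $\mathfrak n^m=0$. Let $\mathcal I$ be the ideal of the graph of $p_0$ in $U\times Y$. The subscheme $U_m$ defined by $\mathcal I^m$ is proper over $Y$. Consider the functions $\delta_i=y_i\circ p_0-y_i$ on $U_m\cap(U_{\mathrm{red}}\times Y)$. Over an analytic neighborhood of $y_0$, they lift to the functions $y_i\circ p^{\mathrm{an}}-y_i$ on $U_m$. The obstruction to lifting is a section of a coherent sheaf on $Y$. So by GAGA, after shrinking $Y$ around $y_0$, they lift to regular functions $h_i$ on $U_m$.

Locally, the completion of $U\times Y$ along the graph is given by $\Oo_U[\![h_1,\dots,h_d]\!]$, since this holds modulo $\mathfrak n$, and $\mathcal I=(\mathfrak n,h_1,\dots,h_d)$. Hence the subscheme of $U_m$ defined by the $h_i$ projects isomorphically to $U$. It is the graph of a proper morphism $p\colon U\to Y$ extending $p_0$.

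By \eqref{eq:an} and GAGA for $p_*L$, there is an algebraic section $s$ of $L$ near $Z_{y_0}$ that vanishes nowhere on $Z_{y_0}$. Shrinking $Y$ again, we may assume that $s$ trivializes $L|_U$ and that $p$ is flat.

\subsection{Descent of the line bundle}
Fix a continuous metric on $L$ over $X$. There is a constant $c$ with
\begin{equation}\label{eq:harnack}
\max_{Z_y}|s|\le c\min_{Z_y}|s|\qquad\text{for all }y\in Y.
\end{equation}
Indeed, the metric induced by a unitary realization is flat on $Z_y$, so $s$ has constant norm there by the maximum principle. Finitely many such metrics, over compact sets covering $A$, suffice, and each is comparable to the fixed one.

After shrinking $Y$, choose a closed subvariety of $U$ that is finite and flat over $Y$, of degree $e$. Choose a smooth projective compactification $Y'$ of $Y$ to which the resulting map $Y\to\Hilb^e(T)$ extends. Let $L'$ be the norm of $L$ along the extended finite flat family. The norm $s'$ of $s$ trivializes $L'|_Y$.

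Let $T'\subset T\times Y'$ be the scheme-theoretic closure of the graph of $p$, with projections $\mu\colon T'\to T$ and $p\colon T'\to Y'$. Then $\mu^{-1}(U)=p^{-1}(Y)\cong U$. By \eqref{eq:harnack}, the section $f=s^e/p^*s'$ of $\mu^*L^e\otimes p^*L'^{-1}$ over $U$ is bounded above and below. So it extends to a trivialization on the normalization of $T'_{\mathrm{red}}$. In local frames, $f$ and $f^{-1}$ are thus integral over $\Oo_{T'}$. Adjoining them inside the direct image of $\Oo_U$ replaces $T'$ by a finite modification, unchanged over $U$, on which
\[
\mu^*L^e\cong p^*L'.
\]
Replace $L$ by $L^e$. The bundle $L'$ is nef, and it is big by \eqref{eq:big}.

\subsection{Extension of sections}
By Kodaira's lemma, there are $a>0$ and an effective divisor $D\supset Y'\setminus Y$ with $aL'-D$ ample. Its preimage $D'=p^*D$ is an effective Cartier divisor, since $U$ is flat over $Y$ and schematically dense in $T'$. Replace $Y$ by $Y'\setminus D$.

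By the Artin--Rees lemma, there is an ideal $\mathcal J\subset\Oo_T$ with zero set $T\setminus U$ that maps injectively to $\mu_*\Oo_{T'}$. Let $T_1$ be the subscheme it defines. For $m\gg0$ the following hold:
\begin{enumerate}
\item[(i)] $\mu_*\Oo_{T'}(-mD')\subset\mathcal J$;
\item[(ii)] $H^1(Y',p_*\Oo_{T'}\otimes L'^{\,r}(-mD))=0$ for all $r\ge am$;
\item[(iii)] $L'^{\,am}(-mD)$ is globally generated.
\end{enumerate}
Here (ii) is Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}, and (iii) is clear. For (i), given $\nu$ we have $\Oo(-mD')\subset\mathcal J^\nu\Oo_{T'}$ for large $m$. By \cite[3.3.2]{EGA}, $\mu_*(\mathcal J^\nu\Oo_{T'})\subset\mathcal J^{\nu-\nu_0}\mu_*\Oo_{T'}$ for a fixed $\nu_0$. Finally, a power of $\mathcal J$ kills $\mu_*\Oo_{T'}/\mathcal J$.

Fix such an $m$. Choose $m'\geq m$ so that the ideal of $(m'-m)D$ kills all $D$-power torsion in $R^1p_*\Oo_{T'}$. Choose a closed subscheme $T_2\supset T_1$ of $T$, supported on $T\setminus U$, with $\mu^{-1}(T_2)\supset m'D'$.

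Suppose that $\sigma\in H^0(T_2,L^r)$ and $\sigma'\in H^0(T',\mu^*L^r)$ agree on $mD'$. Then there is a unique section of $L^r$ on $T$ that restricts to $\sigma$ on $T_1$ and pulls back to $\sigma'$. Indeed, by (i), a local lift of $\sigma$ differs from $\sigma'$ by a section of $\mathcal J\otimes L^r$, and we correct the lift by this section. The results are unique by the choice of $\mathcal J$, so they glue. Taking $\sigma=0$ and using (iii), we see that the stable base locus of $L|_T$ does not meet $U$.

Now let $\sigma\in H^0(T_2,L^r)$ be arbitrary, with $r\ge am$. The obstruction to extending $\mu^*\sigma|_{m'D'}$ locally over $Y'$ is a $D$-power torsion section of $R^1p_*\Oo_{T'}\otimes L'^{\,r}(-m'D)$. By the choice of $m'$, it maps to zero in $R^1p_*\Oo_{T'}\otimes L'^{\,r}(-mD)$. So $\mu^*\sigma|_{mD'}$ extends locally over $Y'$, and by (ii) it extends to a section $\sigma'$ on $T'$. Hence $\sigma|_{T_1}$ extends to $T$. By induction $L|_{T_2}$ is semiample, so the stable base locus of $L|_T$ does not meet $T\setminus U$ either. \qed

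\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

First let $V=L_\ell(\g)$, with $X$ and $\tau$ as in \S\ref{sec:hodge}. By Lemma \ref{lem:nef}, there is an integer $t_1>0$ such that $\Oo(1)+t_1\lambda$ is nef and $t_1\lambda=\tau^*H$ with $H$ ample. We check the hypotheses of Theorem \ref{thm:crit} for $L=\Oo(1)+2t_1\lambda$. Near a fiber $B$ we may identify $L$ with $\Oo(1)$.

Push the flat Hilbert bundle on $B^\sharp$ forward along the finite covering $B^\sharp\to B$, and extend it to a neighborhood that retracts onto $B$. At each point of $B$, the direct sum of the maps $\Theta$ over the sheets is the germ of a unitary realization of $\Oo(1)$ on $X$. By Proposition \ref{prop:theta}, these germs are compatible along $B$. As $B$ is compact, they define a unitary realization $\Phi$ on a neighborhood of $B$.

A path in a leaf of $\Phi$ lifts to a path in a leaf of $\Theta$. Conversely, by Proposition \ref{prop:leaves} and Chow's theorem, the image in $B$ of a leaf of $\Theta$ is a null set in the sense of \S\ref{sec:crit}, so it lies in a leaf of $\Phi$. Hence the leaves of $\Phi$ are the images of the leaves of $\Theta$, which are finite coverings of them. Conditions (1) and (2) now follow from Proposition \ref{prop:leaves}, and $L$ is semiample.

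For general $V$, the bundle $\VV$ is a tensor product of such bundles by \S\ref{sec:coinv}. By Lemma \ref{lem:basic}(2), some twist $\VV\otimes\lambda^t$ is semiample. Let $t_0$ be the infimum of those $t$ for which $\VV\langle t\lambda\rangle$ is nef. It is finite, because $\lambda$ is positive on some curve. The theorem follows from parts (3) and (1) of Lemma \ref{lem:basic}. \qed

\section{The Corollaries}

Let $\VV$ be as in Theorem \ref{thm:main}. Let $F_{\mathrm{ell}}$ be the one dimensional boundary stratum given by a varying elliptic tail, and set $s_0=-(c_1(\VV)\cdot F_{\mathrm{ell}})/(\lambda\cdot F_{\mathrm{ell}})$. For $(g,n)\ne(1,1)$, the formula for $c_1(\VV)$ in \cite{dgt3} gives
\[
s_0=12\,b_{\mathrm{irr}}-b_{1:\emptyset}-\tfrac c2\,\mathrm{rank}\,\VV ,
\]
where $c$ is the central charge, and $-b_{\mathrm{irr}}$ and $-b_{1:\emptyset}$ are the coefficients of $\delta_{\mathrm{irr}}$ and $\delta_{1:\emptyset}$.

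\begin{corx}\label{cor:div}
The divisor $c_1(\VV)+s\lambda$ on $\overline M_{g,n}$ is semiample for every rational $s>s_0$, and is not nef for $s<s_0$.
\end{corx}

\begin{proof}
By Theorem \ref{thm:main} and Lemma \ref{lem:basic}(2), it is semiample for large $s$. So for every $s$ it is nef on the fibers of $\tau$. By \cite[Theorem 0.3]{GKM}, a divisor is nef if it is nonnegative on the one dimensional strata and nef on the locus of flag curves (rational curves with $g$ nodal rational tails). This locus, and all one dimensional strata other than elliptic tails, lie in a fiber of $\tau$. So the divisor is nef exactly when $s\ge s_0$. Now apply Lemma \ref{lem:basic}(3).
\end{proof}

The nefness in Corollary \ref{cor:div} can also be read off from factorization, \cite{fakhr} and \cite{GKM}. The new assertion is semiampleness.

\begin{corx}\label{cor:fib}
For rational $t>t_0$, the ring $\bigoplus_mH^0(\bM_{g,n},\Sym^m\VV\otimes\lambda^{\lfloor mt\rfloor})$ is finitely generated, and the contraction of $\PP(\VV)$ that it defines is independent of $t$. For $V=L_\ell(\g)$, a curve is contracted if and only if the Jacobian of the normalization is constant along it and the function $\Theta_\varphi$ is locally constant up to scale.
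\end{corx}

\begin{proof}
Section rings of semiample divisors are finitely generated. As $\Oo(1)+t_0\lambda$ and $\lambda$ are nef, a curve is contracted exactly when $\lambda$ and $\Oo(1)$ both have degree zero on it. The first condition says that it lies in a fiber of $\tau$. The second then says that it lies in a leaf.
\end{proof}

\section{Examples}\label{sec:ex}

Let $V=L_1(\mathfrak{sl}_2)$. It has central charge $1$, and its nontrivial simple module $W$ has conformal dimension $\frac14$. We use the formula for $c_1$ from \cite{dgt3}.

\begin{example}[The twist is needed]
On $\bM_g$ with $g\geq 2$, the bundle $\VV$ has rank $2^g$, and $c_1(\VV)=2^{g-3}(4\lambda-\delta_{\mathrm{irr}})$. This is negative on $F_{\mathrm{ell}}$, so $t_0>0$. Here $s_0=2^g$, and Corollary \ref{cor:div} says that $a\lambda-\delta_{\mathrm{irr}}$ is semiample for $a>12$. This case was known, through the Torelli map to the perfect cone compactification \cite{Gibney}.
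\end{example}

\begin{example}[No twist need be globally generated]
The bundle $\VV_1(V;W,W)$ on $\bM_{1,2}$ has rank $2$. Restrict it to a smooth fiber $C$ of $\bM_{1,2}\to\bM_{1,1}$. There $\lambda$ and $\delta_{\mathrm{irr}}$ are trivial, and $\psi_1$ and $\psi_2$ have degree $1$. The coefficient of $\delta_{0:\{1,2\}}$ is zero, since the fusion product of $W$ with itself is $V$. So the restriction of $\VV\otimes\lambda^t$ has degree $2(\frac14+\frac14)=1$ for every $t$. A line bundle of degree $1$ on an elliptic curve has a base point. Hence neither $\VV\otimes\lambda^t$ nor its determinant is globally generated.
\end{example}

\section{Questions}

Our argument needs some positivity to spare in the direction of $\lambda$, so it does not reach the threshold itself.

\begin{question}
Is $t_0$ rational, and if so, is $\VV\langle t_0\lambda\rangle$ semiample? Is $c_1(\VV)+s_0\lambda$ always semiample?
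\end{question}

Theorem \ref{thm:crit} makes no reference to VOAs, but the construction of $\Theta$ uses the group $G$. We have no substitute for it when $V$ is not generated in degree 1.

\begin{question}
Let $V$ be strongly rational, and suppose that all its bundles of coinvariants in genus zero are generated by the lowest weight spaces of the modules. Does the conclusion of Theorem \ref{thm:main} hold for $V$?
\end{question}

\end{document}
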